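\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Gel'fand's inverse problem below Lipschitz regularity]
{Gel'fand's inverse problem below Lipschitz regularity and under integral curvature bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Gel'fand's inverse problem on a compact $n$-manifold is uniquely solvable for Riemannian metrics of class $H^s$ for every $s>n/2$, and we prove a $\log$-$\log$ stability estimate in this class. This is the full range of $s$ in which $H^s$ functions are continuous, and it is one derivative below the range in which they are Lipschitz. As a consequence, the problem has a quantitatively stable solution on non-collapsed closed manifolds whose curvature is bounded only in $L^q$, $q>\max\{n/2,n-2\}$. In dimensions three and four this range of $q$ is optimal. The proof rests on a quantitative version of Tataru's unique continuation theorem, in the optimal domain, for these non-Lipschitz metrics.
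\end{abstract}

\maketitle

\section{Introduction}

Gel'fand's inverse problem \cite{G} asks whether a compact Riemannian manifold is determined by the eigenvalues of its Laplacian together with the values of the eigenfunctions on the boundary or, for a closed manifold, on a ball. For smooth metrics the answer is affirmative, by the boundary control method of Belishev and Kurylev \cite{B,BK} and the unique continuation theorem of Tataru \cite{T}. Anderson, Katsuda, Kurylev, Lassas and Taylor \cite{AKKLT} lowered the regularity of the metric to the Zygmund class $C^2_*$, and deduced a qualitative stability theorem for manifolds with bounded Ricci curvature and controlled injectivity radius. Recently Honda and Lu \cite{HoL} reached Lipschitz metrics with a synthetic lower Ricci bound. Quantitative estimates of $\log$-$\log$ type were proved by Bosi, Kurylev and Lassas \cite{BKL2} for closed manifolds, see also \cite{Lu}, and by Burago, Ivanov, Lassas and Lu \cite{BILL} for manifolds with boundary. The last work assumes pointwise bounds on the curvature tensor and on five of its covariant derivatives.

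Scaling suggests that much less should be needed. In the convergence theory of Riemannian manifolds, the geometry is controlled by the $L^q$-norm of the curvature as soon as $q>n/2$. Likewise, a metric of class $H^s$ is almost Euclidean at small scales as soon as $s>n/2$. Under these assumptions the metric is only H\"older continuous, with an exponent that may be arbitrarily small. The obstacle is unique continuation, on which all the results above depend. It fails for general H\"older coefficients, even for elliptic equations \cite{Pl,Mi,Ma}, and in terms of the modulus of continuity the elliptic threshold is essentially the log-Lipschitz condition \cite{J}. The purpose of this paper is to show that Sobolev regularity removes this obstacle.

\smallskip
Throughout the paper we fix
\begin{equation}\label{range}
n\geqslant 2,\qquad 2\leqslant p<\infty,\qquad s>1+\frac{n-2}{p}.
\end{equation}
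For $p=2$ the last condition reads $s>n/2$. We write $H^{s,p}$ for the Bessel potential space and $B_r$ for the Euclidean ball of radius $r$ about the origin. Let $\mathcal M=\mathcal M_n^{s,p}(D,K)$ be the class of compact connected $C^1$ manifolds $M$ of dimension $n$, with or without boundary, equipped with a continuous Riemannian metric $g$ of diameter at most $D$, and having the following property. Every point of $M$ is the origin of a chart with range $B_1\cap\{x_n\geqslant -b\}$, for some $b\geqslant 0$, in which $(g_{ij})$ extends to $\R^n$ with
\begin{equation}\label{chart}
K^{-1}I\leqslant g\leqslant KI,\qquad \|g-I\|_{H^{s,p}(\R^n)}\leqslant K.
\end{equation}
Every compact connected manifold with an $H^{s,p}$ metric belongs to such a class.

Let $0=\lambda_1<\lambda_2\leqslant\cdots$ be the eigenvalues of $-\Delta_g$, with the Neumann condition if $\partial M\neq\emptyset$, and let $\varphi_j$ be real orthonormal eigenfunctions. If $\partial M\neq\emptyset$, the \emph{observation set} is $\Gamma=\partial M$. If $M$ is closed, it is a set $\Gamma$ containing the ball $B(o,1/K)$ about a marked point $o$.

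\begin{definition}
Let $M_1,M_2\in\mathcal M$ either both have boundary or both be closed. Let $\Phi:\Gamma_1\to\Gamma_2$ be a $K$-bi-Lipschitz bijection, with $\Phi(o_1)=o_2$ in the closed case. The spectral data of $M_1$ and $M_2$ are \emph{$\delta$-close} if the eigenfunctions can be chosen so that
$$\Big|\sqrt{\lambda_j^1}-\sqrt{\lambda_j^2}\Big|\leqslant\delta,\qquad \sup_{\Gamma_1}\big|\varphi_j^1-\varphi_j^2\circ\Phi\big|\leqslant\delta\qquad\text{for all }j\leqslant\delta^{-1}.$$
\end{definition}

Our main result is the following.

\begin{theorem}\label{main}
There are positive constants $\delta_0,C_1,C_2$, depending only on $n,s,p,D,K$, such that the following holds. If the spectral data of $M_1,M_2\in\mathcal M_n^{s,p}(D,K)$ are $\delta$-close with $\delta<\delta_0$, then their Gromov--Hausdorff distance satisfies
\begin{equation}\label{loglog}
d_{GH}(M_1,M_2)\leqslant C_1\big(\log|\log\delta|\big)^{-C_2}.
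\end{equation}
In particular, two compact connected manifolds with $H^s$ metrics, $s>n/2$, and the same spectral data are isometric.
\end{theorem}

Theorem \ref{main} has a coordinate-free consequence for smooth manifolds. Call $M$ \emph{$v$-noncollapsed} if $\vol B(x,r)\geqslant vr^n$ for all $x\in M$ and $r\leqslant 1$. Denote by $R_M$ the curvature tensor and by $S$ the second fundamental form of $\partial M$.

\begin{theorem}\label{curv}
Consider smooth, compact, connected, $v$-noncollapsed $n$-manifolds of diameter at most $D$. Suppose that the observation sets are the boundaries or, in the closed case, balls of a fixed radius, and that $\Phi$ is an isometry.
\begin{enumerate}[(1)]
\item If $q>\max\{n/2,n-2\}$, then \eqref{loglog} holds with uniform constants for closed manifolds with $\|R_M\|_{L^q}\leqslant K_1$.
\item If $n=3$, then \eqref{loglog} holds with uniform constants for manifolds with boundary satisfying $\|\mathrm{Ric}_M\|_{L^2}+\|S\|_{L^4(\partial M)}\leqslant K_1$.
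\item If $n\geqslant 3$, then for suitable $D,v,K_1$ there is no stability estimate at all for closed manifolds with $\|R_M\|_{L^{n/2}}\leqslant K_1$.
\end{enumerate}
Thus in dimensions three and four, an $L^q$ bound on the curvature stabilizes the problem if and only if $q>n/2$.
\end{theorem}

\begin{remark}
The rate in \eqref{loglog} is that of \cite{BILL,BKL2}, and we do not claim that it is optimal. For $n\geqslant 5$, Theorem \ref{curv} says nothing about the range $n/2<q\leqslant n-2$. Our method does not settle Problem A of \cite{HoL}, in which the only curvature assumption is a lower Ricci bound.
\end{remark}

The main ingredient is a unique continuation theorem for the wave operator. Let
$$G_\mu(t)=(\mu/2\pi)^{1/2}e^{-\mu t^2/2},$$
and let $*$ denote convolution in time. For $x\in M$ and $h>0$, put $O_h(x)=B(x,h)$ if $x\notin\partial M$, and $O_h(x)=B(x,h)\cap\partial M$ if $x\in\partial M$. The distance to the empty set is infinite.

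\begin{theorem}\label{uc}
There are $h_0,C>0$, depending only on $n,s,p,D,K$, with the following property. Let $M\in\mathcal M$, $x_0\in M$ and $0<h<h_0$. Let $u$ be a Borel function on $M\times\R$ with $|u|\leqslant 1$, which on $M\times(-T,T)$ is a continuous $H^1_{loc}$ solution of $(\partial_t^2-\Delta_g)u=0$ with the Neumann condition. If
$$|u|\leqslant e^{-\Lambda}\quad\text{on }O_h(x_0)\times(-T,T),$$
then
$$|G_\mu*u(x,t)|\leqslant 3\exp(-h^C\mu)\qquad\text{for }0<\mu\leqslant\exp(-h^{-C})\Lambda,$$
whenever $d(x,x_0)+|t|\leqslant T-Ch$ and either $d(x,\partial M)\geqslant h^2$ or $d(x,x_0)\leqslant h^2$.
\end{theorem}

Letting $\Lambda,\mu\to\infty$ and then $h\to0$, one obtains Tataru's theorem for these metrics: a wave that vanishes near $x_0$ for $|t|<T$ vanishes in the whole double cone $\{d(x,x_0)+|t|<T\}$.

Let us explain the idea. A Carleman estimate for the Laplacian requires the Hessian of the weight to dominate the Christoffel symbols, which are unbounded here. However, only traces of the Hessian over two-dimensional planes enter the estimate. The function $|x|^{2-\gamma}$ is strictly subharmonic on every plane when $\gamma<2$, and \eqref{range} implies that $\nabla g$ is large only near sets of dimension less than two. We spread a Riesz potential over those sets and add it to the weight. This supplies the missing convexity while changing the weight only slightly in $C^1$.

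For the wave operator, the trace is replaced by a weighted trace that degenerates as the surface becomes characteristic. We therefore localize the time derivative near a single complex frequency and adapt the potential to that frequency. Finally, geodesics of our metrics may branch, so we do not reconstruct the manifold from its boundary distance functions. We compare the two manifolds directly, through the kernel of the operator $\varphi_j^1\mapsto\varphi_j^2$.

Several ingredients come from earlier work. Carleman weights adapted to the equation or to the solution appear in \cite{W,KT}. Functions that are subharmonic on planes, with Riesz kernels as the model, are studied in \cite{HaL}, and our covering argument is the classical one for Hausdorff content. The localization in time frequency is a form of Tataru's method \cite{T}. The propagation of smallness of low frequencies follows \cite{BKL1,LL}, and the maximum principle in a quadrant is used as in \cite{LL}. The operator $\varphi_j^1\mapsto\varphi_j^2$ is a transformation operator of Gel'fand--Levitan type, and it is implicit in the boundary control method.

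\smallskip
Section \ref{pre} collects standard facts. Theorem \ref{uc} is proved in Section \ref{sec-uc}, and Theorems \ref{main} and \ref{curv} in Section \ref{sec-comp}. Three elementary lemmas are postponed to Section \ref{tech}.

\section{Preliminaries}\label{pre}

\subsection{Geometry of the class}
The letters $C,c$ denote positive constants depending only on $n,s,p,D,K$. Lowering $s$ if necessary, we may assume that
$$\alpha:=s-\frac np\in(0,1),\qquad m:=n-(s-1)p=p(1-\alpha)\in(0,2).$$
The metric is bounded in $C^\alpha$ in the charts \eqref{chart}, and the ranges of these charts are convex. Hence, after a linear change of coordinates making $g(z)=I$,
\begin{equation}\label{eucl}
d(x,y)=\big(1+O(r^\alpha)\big)|x-y|\qquad\text{for }x,y\in B(z,r),\ r\leqslant c.
\end{equation}
We call such coordinates \emph{normalized at $z$}. Since $M$ is a length space of diameter at most $D$, it is covered by a bounded number of charts, and $c\leqslant\vol(M)\leqslant C$.

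A metric on $B_2$ is \emph{$\eta$-flat} if it extends to $\R^n$ with $\|g-I\|_{H^{s,p}}\leqslant\eta$. By Lemma \ref{rescale}, magnifying normalized coordinates by a factor $1/r$ gives a $Cr^\alpha$-flat metric.

\subsection{Wave operator and eigenfunctions}\label{standard}
All equations are understood in the weak sense. We use the following facts, which hold for bounded measurable metrics. At the boundary, the local estimates reduce to interior ones by even reflection.

If $v$ solves the wave equation over a ball of radius $r$, then $\Delta_g\partial_t^kv=\partial_t^{k+2}v$. Iterating the De Giorgi--Nash--Moser estimates (see \cite[Chapter 8]{GT}) bounds the $H^1$-norm and a H\"older norm of $v(\cdot,t)$, on a proportionally smaller ball, by $Cr^{-C}\max_{k\leqslant 2n}\|\partial_t^kv(\cdot,t)\|_{L^2}$. On such a ball, a function with H\"older norm at most $A$ and $L^2$-norm at most $\eta A$ is bounded by $Cr^{-C}\eta^cA$. We refer to this as \emph{interpolation}.

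The same estimates and the min-max principle give
\begin{equation}\label{weyl}
cj^{2/n}\leqslant 1+\lambda_j\leqslant Cj^{2/n},\qquad \|\varphi_j\|_{C^{0,c}(M)}\leqslant Cj^C.
\end{equation}
Finally, $\cos(t\sqrt{-\Delta_g})$ enlarges supports by distance at most $|t|$, see e.g.\ \cite{S}.

\subsection{Notations}
Let $\kappa\in(0,1)$ be a parameter. A function $u$ with $|u|\leqslant1$ is \emph{$L$-small} on a set $E\subset M\times\R$ if
$$|G_\mu*u|\leqslant 3e^{-\kappa\mu}\quad\text{on }E\text{ for all }0<\mu\leqslant L.$$
The condition is vacuous for $L\leqslant1/\kappa$. Gaussians form a convolution semigroup, and $\int_{|t|>\sigma}G_\mu\leqslant e^{-\sigma^2\mu/2}$. Hence, if $|G_{\mu_1}*u|\leqslant e^{-\Lambda_1}$ on $\{x\}\times[t-\sigma,t+\sigma]$, where $\mu_1=\infty$ is allowed, then
\begin{equation}\label{lower}
|G_\mu*u(x,t)|\leqslant e^{-\Lambda_1}+e^{-\sigma^2\mu/2}\qquad\text{for }\mu\leqslant\mu_1.
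\end{equation}
In particular $u$ is $\min\{\mu_1,\Lambda_1\}$-small at $(x,t)$, provided that $\kappa\leqslant\sigma^2/2$.

\section{Unique continuation for Sobolev metrics}\label{sec-uc}

We write $x=(x_1,x')$ and let $e_1$ be the first coordinate vector.

\subsection{Construction of the weight}
Fix $\gamma$ with $\max\{m,1\}<\gamma<2$.

\begin{lemma}\label{weight}
Let $g$ be $\eta$-flat with $\eta\leqslant c$, let $0<\beta\leqslant1$, and let $N\in\mathbb N$. There are a smooth metric $\hat g$ and smooth functions $\psi$ and $W\geqslant0$ such that on $B_1$,
\begin{gather}
\partial_1^2\psi+\beta^2\partial_e^2\psi\geqslant(2-\gamma)W\quad\text{for every unit vector }e\perp e_1,\label{w1}\\
|\psi|+|\nabla\psi|+|\hat g-I|\leqslant C\beta^{-1}\eta^{1/2},\qquad W\leqslant C2^{(1-\alpha/2)N},\label{w2}\\
|\nabla^2\psi|+2^{-N}\big(|\nabla^3\psi|+|\nabla W|\big)\leqslant C\beta^{-3}W,\label{w3}\\
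|\nabla\hat g|+2^{-N}|\nabla^2\hat g|+2^N|g-\hat g|\leqslant C\beta^{-2}\eta^{1/2}W.\label{w4}
\end{gather}
\end{lemma}

\begin{proof}
Let $g-I=\sum_{k\geqslant0}g_k$ be a Littlewood--Paley decomposition, so that $\|g_k\|_{L^p}\leqslant C\eta2^{-ks}$. Put $\hat g=I+\sum_{k\leqslant N}g_k$. Let $\mathcal D_k$ be the set of dyadic cubes of side $2^{-k}$ in $[-1,1)^n$. For $Q\in\mathcal D_k$ with $k\leqslant N$, set
$$a_Q=\sup_Q\big(|\nabla g_k|+2^{-k}|\nabla^2g_k|\big),$$
and add $2^N\sup_Q|g-\hat g|$ to this number when $k=N$. The Sobolev inequality on each cube and Bernstein's inequality give
$$\Big(\sum_{Q\in\mathcal D_k}\sup_Q|\nabla^ig_k|^p\Big)^{1/p}\leqslant C2^{k(i+n/p)}\|g_k\|_{L^p}\leqslant C\eta2^{k(i-\alpha)},\qquad i=0,1,2,$$
for every $k\geqslant0$. We sum the case $i=0$ over $k>N$ to handle the added term, and obtain
\begin{equation}\label{aQ}
\sum_{Q\in\mathcal D_k}a_Q^p\leqslant C\eta^p2^{km},\qquad 0\leqslant k\leqslant N.
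\end{equation}

For a cube $Q$ with center $x_Q$ and side $r_Q$, define
$$\rho_Q=\big(r_Q^2+(x_1-x_{Q,1})^2+\beta^{-2}|x'-x_Q'|^2\big)^{1/2},\qquad
\psi_Q=\frac{r_Q^\gamma\rho_Q^{2-\gamma}}{2-\gamma},\qquad W_Q=\frac{r_Q^\gamma}{\rho_Q^\gamma}.$$
In the variables $(x_1,x'/\beta)$, the Hessian of $\psi_Q$ is $W_Q(I-\gamma\,\nu\otimes\nu)$ for a vector $\nu$ with $|\nu|\leqslant1$. Its trace over any plane is therefore at least $(2-\gamma)W_Q$. Thus $(\psi_Q,W_Q)$ satisfies \eqref{w1}, and it satisfies \eqref{w3} if $r_Q\geqslant2^{-N}$. Moreover,
\begin{equation}\label{single}
|\nabla\psi_Q|\leqslant\beta^{-1}r_Q^\gamma\rho_Q^{1-\gamma},\qquad W_Q\geqslant c\beta^2\ \text{ on }Q.
\end{equation}

For $k\leqslant N$ and $j\in\mathbb Z$, let $E_{kj}$ be the union of the cubes $Q\in\mathcal D_k$ with $2^{j-1}<a_Q\leqslant2^j$. Among the covers of $E_{kj}$ by cubes from $\mathcal D_0\cup\dots\cup\mathcal D_k$, choose a cover $\mathcal C_{kj}$ that minimizes $\Sigma_{kj}=\sum_{Q\in\mathcal C_{kj}}r_Q^\gamma$. Comparing with the coarsest and the finest cover and using \eqref{aQ}, we find
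$$\Sigma_{kj}\leqslant C\min\big\{1,\ \eta^p2^{-jp}2^{-k(\gamma-m)}\big\}.$$
Since $p>\gamma>m$, it follows that
\begin{equation}\label{content}
\sum_{k,j}2^j\,\Sigma_{kj}^{1/\gamma}\leqslant C\eta\sum_k2^{-k(\gamma-m)/p}\leqslant C\eta.
\end{equation}
By minimality, the cubes of $\mathcal C_{kj}$ contained in a dyadic cube $Q'$ contribute at most $r_{Q'}^\gamma$ to $\Sigma_{kj}$. As $\rho_Q(x)\geqslant\max\{r_Q,|x-x_Q|\}$, this gives
$$\sum_{Q\in\mathcal C_{kj},\ \rho_Q(x)\leqslant r}r_Q^\gamma\leqslant C\min\{r^\gamma,\Sigma_{kj}\}\qquad\text{for all }x\text{ and all }r>0.$$
Summing over dyadic $r\geqslant2^{-k}$ and using $\gamma>1$, we get
\begin{equation}\label{sums}
\sum_{Q\in\mathcal C_{kj}}r_Q^\gamma\rho_Q^{1-\gamma}\leqslant C\,\Sigma_{kj}^{1/\gamma},\qquad\sum_{Q\in\mathcal C_{kj}}W_Q\leqslant C(k+1).
\end{equation}

Now define the finite sums
$$\psi=\eta^{-1/2}\sum_{k,j}2^j\sum_{Q\in\mathcal C_{kj}}\big(\psi_Q-\psi_Q(0)\big),\qquad W=\eta^{-1/2}\sum_{k,j}2^j\sum_{Q\in\mathcal C_{kj}}W_Q.$$
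The inequalities \eqref{w1} and \eqref{w3} hold term by term. The bounds on $\psi$ in \eqref{w2} follow from \eqref{single}--\eqref{sums}, and $|\hat g-I|\leqslant C\eta$. The bound on $W$ follows from \eqref{sums}, because $E_{kj}$ is empty unless $2^j\leqslant C\eta2^{k(1-\alpha)}$. Finally, the left side of \eqref{w4} at $x$ is at most $\sum_{Q\ni x}a_Q$, which is at most $C\beta^{-2}\eta^{1/2}W(x)$ by \eqref{single}.
\end{proof}

\subsection{A Carleman estimate}
Let
$$\phi_0(x)=x_1+\tfrac12x_1^2-\tfrac14|x'|^2.$$
In the next proposition, $a\tau+X$ plays the role of the conjugated time derivative.

\begin{proposition}\label{carleman}
Let $0<\eps\leqslant1/4$ and $|a|\leqslant1-\eps$. There is $R\in[\eps^C,1/4]$ with the following property. Let $0<\sigma<1$, let $g$ be $\eta$-flat with $\eta\leqslant\eps^C\sigma^2$, and let $\tau\geqslant\eps^{-C}$. Let $X$ be an operator on a Hilbert space $\mathcal H$ with
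$$\|X\|\leqslant R\tau,\qquad\|[X,X^*]\|\leqslant2e^{2R}\tau.$$
If $v\in H^1(B_R;\mathcal H)$ is supported in $\overline B_{R/2}$ and $\big(\Delta_g-(a\tau+X)^2\big)v=f_0+\Div_gf_1$, then
$$\|e^{\tau\phi_0}v\|_{L^2}\leqslant e^{\sigma\tau}\big(\|e^{\tau\phi_0}f_0\|_{L^2}+\|e^{\tau\phi_0}f_1\|_{L^2}\big).$$
\end{proposition}

\begin{proof}
In this proof, $\lesssim$ and $O(\cdot)$ hide factors $\eps^{-C}$. Apply Lemma \ref{weight} with $\beta^2=1-a^2\geqslant\eps$ and with $2^{(1+\alpha/4)N}$ comparable to $\tau$. Put $\phi=\phi_0+\psi$ and $V=1+W$. Then
\begin{equation}\label{scales}
V\lesssim2^N\lesssim\tau^{1-c},\qquad\tau2^{-2N}V\lesssim\tau^{-c}.
\end{equation}
Let $\omega=R+\eta^{1/2}+\tau^{-c}$. On $B_R$ we have
$$|\hat g-I|+|\nabla\phi-e_1|\lesssim\omega,\qquad|\Hess_{\hat g}\phi-\nabla^2\phi|\lesssim\omega V,\qquad|\nabla^2\phi|+2^{-N}|\nabla\Delta_{\hat g}\phi|\lesssim V.$$
Write $Z=(a\tau+X)^2=Z_1+iZ_2$ with $Z_1,Z_2$ self-adjoint. Then
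\begin{equation}\label{Z}
\|Z-a^2\tau^2\|\leqslant3R\tau^2,\qquad\tfrac12\|[Z^*,Z]\|\leqslant2\|a\tau+X\|^2\|[X,X^*]\|\leqslant(4a^2+CR)\tau^3.
\end{equation}

\emph{Step 1: the smooth metric.} Let $v\in H^2$ have compact support in $B_R$. All operations in this step refer to $\hat g$. We have $P:=e^{\tau\phi}(\Delta-Z)e^{-\tau\phi}=P_s+P_a$, where
$$P_s=\Delta+\tau^2|\nabla\phi|^2-Z_1,\qquad P_a=-2\tau\nabla\phi\cdot\nabla-\tau\Delta\phi-iZ_2$$
are symmetric and antisymmetric, respectively. Set
$$Y=\|P_sv\|^2+\|P_av\|^2,\qquad I=I(v)=\int V\big(\tau^3|v|^2+\tau|\nabla v|^2\big).$$
Since $Z$ does not depend on $x$, the usual commutator identity reads
\begin{equation}\label{comm}
\begin{split}
\|Pv\|^2=Y&+4\tau\int\Hess\phi(\nabla v,\nabla v)+4\tau^3\int\Hess\phi(\nabla\phi,\nabla\phi)|v|^2\\
&+\tau\int\nabla\Delta\phi\cdot\nabla|v|^2+\tfrac12\int\big\langle[Z^*,Z]v,v\big\rangle.
\end{split}
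\end{equation}
The term with $\nabla\Delta\phi$ is $O(\omega I)$ by \eqref{scales}.

We need two auxiliary bounds. First, let $f$ be a real function with $|f|\lesssim V$ and $|\nabla f|\lesssim2^NV$. Pair $P_sv$ with $\tau fv$, and note that $\tau^2|\nabla\phi|^2-Z_1=\beta^2\tau^2+O(\omega\tau^2)$ and $\tau^2\|Vv\|^2\lesssim\omega I$. This gives
\begin{equation}\label{aux1}
\Big|\tau\int f\big(|\nabla v|^2-\beta^2\tau^2|v|^2\big)\Big|\lesssim\omega^{1/2}(I+Y).
\end{equation}
Second, $|2\tau\partial_1v+P_av|\lesssim\omega\tau(|\nabla v|+\tau|v|)$, so
\begin{equation}\label{aux2}
\tau\int V|\partial_1v|^2\lesssim\omega(I+Y).
\end{equation}

Define the function $\ell$ by
$$\partial_1^2\phi+\beta^2\ell=a^2+\tfrac12\beta^2+(2-\gamma)W.$$
For every unit vector $e\perp e_1$ we have $\partial_1^2\phi_0+\beta^2\partial_e^2\phi_0=a^2+\beta^2/2$. Hence \eqref{w1} says that $\partial_e^2\phi\geqslant\ell$, and therefore
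$$\Hess\phi(\nabla v,\nabla v)\geqslant\ell|\nabla v|^2-O\big(V|\partial_1v||\nabla v|+\omega V|\nabla v|^2\big).$$
Also $\Hess\phi(\nabla\phi,\nabla\phi)=\partial_1^2\phi+O(\omega V)$. By \eqref{w3}, we may take $f=\ell$ in \eqref{aux1}. Inserting these bounds, \eqref{Z} and \eqref{aux2} into \eqref{comm}, we obtain
$$\|Pv\|^2\geqslant Y+4\tau^3\int\big(\tfrac12\beta^2+(2-\gamma)W\big)|v|^2-O\big(\omega^{1/2}(I+Y)\big).$$
Together with \eqref{aux1} for $f=V$, this yields $I+Y\lesssim\|Pv\|^2+\omega^{1/2}(I+Y)$. So far the implied constants do not depend on $R$. We now fix $R$ to be a sufficiently high power of $\eps$. For $\eta$ and $\tau$ as in the statement, the last term is absorbed, and
\begin{equation}\label{L2}
I(v)\lesssim\|Pv\|^2.
\end{equation}

\emph{Step 2: sources in divergence form.} Give $H_0^1(B_R;\mathcal H)$ the norm $\|z\|_1=\|\nabla z\|+\tau\|z\|$, and let $\|\cdot\|_{-1}$ be the dual norm. Let $v\in H^1$ be supported in $\overline B_{R/2}$. By the Lax--Milgram lemma, the equation $(P-10\tau^2)z=Pv$ has a solution $z\in H_0^1$ with $\|z\|_1\lesssim\|Pv\|_{-1}$. Take $\chi\in C_c^\infty(B_R)$ equal to one near $\overline B_{R/2}$. Then
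$$P(v-\chi z)=-10\tau^2\chi z-[P,\chi]z$$
has $L^2$-norm $O(\tau\|z\|_1)$. In particular $v-\chi z\in H^2$. Moreover $I(\chi z)\lesssim\tau^2\|z\|_1^2$, because $V\lesssim\tau$. Hence \eqref{L2} gives
\begin{equation}\label{Hm}
I(v)\lesssim\tau^2\|Pv\|_{-1}^2.
\end{equation}

\emph{Step 3: the original metric.} When $\hat g$ is replaced by $g$, the weak form of $Pv$ tested on a function $\zeta$ changes by at most $C\int|g-\hat g|(|\nabla v|+\tau|v|)(|\nabla\zeta|+\tau|\zeta|)$. By \eqref{w4} and \eqref{scales}, the resulting error in \eqref{Hm} is
$$\lesssim\tau^22^{-2N}\int V^2\big(|\nabla v|^2+\tau^2|v|^2\big)\lesssim\tau^{-c}I(v),$$
and it can be absorbed. For $v$ as in the statement, we apply the result to $e^{\tau\phi}v$ and get
$$\tau^{1/2}\|e^{\tau\phi}v\|\lesssim\|e^{\tau\phi}f_0\|+\|e^{\tau\phi}f_1\|.$$
The factor $\tau^{1/2}$ absorbs the constant, and $|\phi-\phi_0|\leqslant\sigma/2$ by \eqref{w2}.
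\end{proof}

\subsection{Local propagation of smallness}

\begin{lemma}\label{local}
Let $0<\eps\leqslant1/4$. There are $\sigma,\eta\geqslant\eps^C$ such that the following holds for all $|a|\leqslant1-\eps$ and $\kappa\leqslant\sigma^2/2$. Let $g$ be $\eta$-flat. Let $|u|\leqslant1$ on $B_2\times\R$, and let $u$ solve the wave equation in $B_2\times(-2,2)$. If $u$ is $L$-small on
$$\{|x|\leqslant1,\ |t|\leqslant1,\ x_1-at\geqslant\sigma\},$$
then $u$ is $\eps^C\kappa L$-small at the origin.
\end{lemma}

\begin{proof}
Let $R$ be given by Proposition \ref{carleman}. Put $\sigma=c\eps R^3$ with $c$ small, and let $\eta$ be as required in that proposition. Set $\Lambda=\kappa L$. The conclusion is vacuous unless $\Lambda\geqslant\eps^{-C}\kappa^{-1}$, where we may take $C$ as large as we like. So we assume this inequality; in particular $L\leqslant\Lambda^2$. In this proof, $\lesssim$ hides factors $\Lambda^C$.

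Let $w$ be the convolution of $u$ with $G_L$ times a smooth cut-off that is supported in $(-1,1)$ and equals one on $[-1/2,1/2]$. Then $|w|\leqslant1$ and $|w-G_L*u|\leqslant e^{-L/8}$. For $|t|<1$, the function $w$ solves the wave equation, and $\partial_t^2w$ and the local $H^1$ and H\"older norms of $w$ are $\lesssim1$. Write $y=x_1-at$. By hypothesis $|w|\leqslant4e^{-\Lambda}$ where $y\geqslant\sigma$ and $|x|,|t|\leqslant1$. Caccioppoli's inequality for $(\partial_t^2+\Delta_g)w=2\partial_t^2w$ shows that
\begin{equation}\label{known}
\|w\|_{H^1(\{y\geqslant2\sigma,\ |(x,t)|\leqslant R\})}\lesssim e^{-\Lambda/2}.
\end{equation}

\emph{Step 1: cutting off.} Let
$$\Theta=\phi_0(x)-at-\tfrac12t^2=y\Big(1+\frac{x_1+at}2\Big)-\frac{1-a^2}2t^2-\frac{|x'|^2}4.$$
On the set $\{y\leqslant2\sigma,\ |(x,t)|\leqslant R\}$ we have
$$\Theta\leqslant4\sigma-\tfrac12|y|-\tfrac12\eps t^2-\tfrac14|x'|^2.$$
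By the choice of $\sigma$, this is at most $-100\sigma$ if also $|(x,t)|\geqslant R/4$. Let $\chi$ be a cut-off supported in $\{|(x,t)|\leqslant R/2\}$ and equal to one on $\{|(x,t)|\leqslant R/4\}$. For $\eps^{-C}\leqslant\tau\leqslant\Lambda/4$, regard
$$F=e^{-\tau(at+t^2/2)}\chi w$$
as a function of $x$ with values in $\mathcal H=L^2(\R_t)$. We have
$$(\Delta_g-\partial_t^2)(\chi w)=\Div_g(w\nabla\chi)+\langle\nabla\chi,\nabla w\rangle_g-2\chi_tw_t-\chi_{tt}w.$$
Hence \eqref{known} and the bounds on $\Theta$ give
\begin{equation}\label{Feq}
\begin{gathered}
\big(\Delta_g-(a\tau+\partial_t+\tau t)^2\big)F=f_0+\Div_gf_1,\\
\|e^{\tau\phi_0}f_0\|+\|e^{\tau\phi_0}f_1\|\lesssim e^{-100\sigma\tau},\qquad\|e^{\tau\phi_0}F\|\lesssim e^{4\sigma\tau}.
\end{gathered}
\end{equation}

\emph{Step 2: localizing the time derivative.} Write $\partial_t+\tau t=\sqrt{2\tau}\,\mathfrak a$. Let $(\mathbf h_k)_{k\geqslant0}$ be the orthonormal Hermite basis, with $\mathbf h_0=(\tau/\pi)^{1/4}e^{-\tau t^2/2}$ and $\mathfrak a\mathbf h_k=\sqrt k\,\mathbf h_{k-1}$. Put $k_*=\lfloor R^2\tau/20\rfloor$ and define
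$$\mathcal E\mathbf h_k=e^{-Rk}\mathbf h_k,\qquad X\mathbf h_k=e^R\sqrt{2\tau\min\{k,k_*\}}\;\mathbf h_{k-1}.$$
The operator $X$ satisfies the hypotheses of Proposition \ref{carleman}. Since $\mathcal E\mathfrak a=e^R\mathfrak a\mathcal E$, the operator
$$\mathcal E(a\tau+\sqrt{2\tau}\,\mathfrak a)^2-(a\tau+X)^2\mathcal E$$
annihilates $\mathbf h_k$ for $k\leqslant k_*$. It is a sum of two weighted shifts, and its norm is at most $C\tau^2\sup_{k>k_*}ke^{-Rk}\lesssim e^{-104\sigma\tau}$. We apply $\mathcal E$ to \eqref{Feq} and use Proposition \ref{carleman}. As $\phi_0\geqslant-2\sigma$ on $B_\sigma$, the result is
\begin{equation}\label{EF}
\|\mathcal EF\|_{L^2(B_\sigma;\mathcal H)}\lesssim e^{-97\sigma\tau}.
\end{equation}

Fix $|t_0|\leqslant\sigma$. Let $b=\sigma\Lambda/C_*$ and $\mu=\sigma b$, where $C_*$ is a large absolute constant. Put $f(t)=G_\mu(t_0-t)$ and $\vartheta(t)=-at-t^2$, and consider the entire function
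$$J(\tau)=\int f(t)\,e^{\tau\vartheta(t)}(\chi w)(\cdot,t)\,dt\ \in L^2(B_\sigma).$$
The $k$-th Hermite coefficient of $e^{i\xi t}\mathbf h_0$ has modulus $e^{-z^2/2}z^k/\sqrt{k!}$, where $z=|\xi|/\sqrt{2\tau}$. Since $e^{2R}\leqslant2$, it follows that $\|\mathcal E^{-1}(e^{i\xi t}\mathbf h_0)\|\leqslant e^{\xi^2/4\tau}$. As $|\hat f(\xi)|=e^{-\xi^2/2\mu}$, we get $\|\mathcal E^{-1}(fe^{-\tau t^2/2})\|\lesssim1$ for $\tau\geqslant\mu$. Pairing this vector with $\mathcal EF$ and using \eqref{EF}, we obtain
$$\|J(\tau)\|\lesssim e^{-97\sigma\tau}\qquad\text{for }\mu\leqslant\tau\leqslant\Lambda/4.$$

\emph{Step 3: removing the weight.} For $\re\tau\geqslant0$ we have $\|J(\tau)\|\leqslant e^{\re\tau}$. So the subharmonic function
$$U(\tau)=\log\|J(\tau)\|+97\sigma\re\tau-2\mu-C\log\Lambda$$
is at most $2\re\tau$ in the right half-plane, and it is nonpositive on $i\R\cup[0,\Lambda/4]$. Map the first or the fourth quadrant to a half-plane by $\tau\mapsto\tau^2$. There $U$ grows at most like the square root of the modulus, so it is dominated by its Poisson integral:
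$$U(\tau)\leqslant\frac1\pi\int_{\Lambda^2/16}^\infty\frac{2\sqrt\zeta\,|\im\tau^2|}{|\zeta-\tau^2|^2}\,d\zeta\leqslant\frac{C\,\re\tau\,|\im\tau|}{\Lambda}\qquad\text{for }|\tau|\leqslant\Lambda/8.$$
On the line $\re\tau=b$, the last bound also holds for $|\tau|>\Lambda/8$, because $U\leqslant2b$ there.

Consider the smoothed step function
$$H(\vartheta)=\int_{-\infty}^{\vartheta+10\sigma}G_\Lambda=\frac1{2\pi i}\int_{\re\tau=b}e^{\tau(\vartheta+10\sigma)+\tau^2/2\Lambda}\,\frac{d\tau}\tau.$$
The bound on $U$ gives
$$\Big\|\int fH(\vartheta)\chi w\,dt\Big\|_{L^2(B_\sigma)}\lesssim e^{2\mu-87\sigma b}\int e^{(b^2-\xi^2+Cb|\xi|)/2\Lambda}\,d\xi\lesssim e^{-85\mu+Cb^2/\Lambda}\leqslant e^{-\mu},$$
if $C_*$ is large. For $|t|\leqslant2\sigma$ we have $\vartheta\geqslant-4\sigma$, so $1-H(\vartheta)\leqslant e^{-\sigma^2\Lambda}$. The mass of $f$ outside this interval is at most $e^{-\sigma^2\mu/2}$. Hence $\int f\chi w\,dt$ has norm $\lesssim e^{-\sigma^2\mu/2}$ in $L^2(B_\sigma)$. By interpolation, its value at $x=0$ is $\lesssim e^{-c\sigma^2\mu}$.

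Removing $\chi$ and replacing $w$ by $G_L*u$ cause errors of at most the same size. Thus
$$|G_\mu*G_L*u(0,t_0)|\leqslant\exp(-\eps^C\Lambda)\qquad\text{for }|t_0|\leqslant\sigma,$$
and the lemma follows from \eqref{lower}.
\end{proof}

The next lemma shows that smallness spreads with speed almost one.

\begin{lemma}\label{step}
Let $\eps\leqslant c$, $r\leqslant\eps^C$ and $\kappa\leqslant\eps^Cr^2$. Let $B(z,3r)$ be an interior ball for a metric satisfying \eqref{chart}. Let $|u|\leqslant1$ on $B(z,3r)\times\R$, and let $u$ solve the wave equation for $|t|<2r$. If $u$ is $L$-small on $B(z,r)\times\{|t|\leqslant(1+C\eps)r\}$, then $u$ is $\kappa^{\eps^{-C}}L$-small on $B(z,2r)\times\{0\}$.
\end{lemma}

\begin{proof}
Use coordinates centered and normalized at $z$, and take $(1-\eps)r$ as the unit of length and time. Then $\overline B_1\subset B(z,r)$ and $B(z,2r)\subset B_{2+4\eps}$. Put
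$$f(x,t)=|x|+(1-\eps)\sqrt{t^2+\eps^2},$$
$$E_\lambda=\{|x|\geqslant1,\ f\leqslant\lambda\}\cup\{|x|\leqslant1,\ |t|\leqslant1+20\eps\}.$$
By hypothesis, $u$ is $L$-small on $E_1$.

Let $\sigma$ be as in Lemma \ref{local}, and let $\varrho=c\eps\sigma$. Suppose that $u$ is $L'$-small on $E_\lambda$ for some $\lambda\leqslant2+5\eps$, and let $q\in E_{\lambda+\varrho\sigma/2}\setminus E_\lambda$. Move the origin to $q$, rotate so that $e_1=-\nabla_xf(q)$, and magnify by $1/\varrho$. The resulting metric is $Cr^\alpha$-flat. With $a=\partial_tf(q)$ we have $|a|\leqslant1-\eps$, and in the new coordinates
$$f\leqslant f(q)-\varrho(x_1-at)+C\varrho^2/\eps\qquad\text{for }|x|,|t|\leqslant1.$$
So $f\leqslant\lambda$ on the set appearing in Lemma \ref{local}. In the old coordinates, this set also lies in $\{|t|\leqslant1+20\eps\}$. Hence it is contained in $E_\lambda$.

Magnifying time by $1/l$ replaces $(\kappa,L')$ by $(\kappa/l^2,l^2L')$. Therefore Lemma \ref{local} applies, and it shows that $u$ is $\kappa^2L'$-small at $q$. After at most $\eps^{-C}$ such steps we reach $E_{2+5\eps}$, which contains $B(z,2r)\times\{0\}$.
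\end{proof}

\subsection{Proof of Theorem \ref{uc}}
We take $\eps=h$, and choose $r$ and then $\kappa$ to be sufficiently high fixed powers of $h$. Below, $\theta$ denotes numbers of the form $\exp(-h^{-C})$. We may assume that $\Lambda\geqslant\exp(h^{-C})$ with $C$ large, since otherwise the conclusion is trivial. Again $\lesssim$ hides powers of $\Lambda$.

Consider a curve of length $l\leqslant D+1$ that stays at distance more than $3r$ from the boundary. Apply Lemma \ref{step}, and its translates in time, at points spaced by $r$ along the curve. This gives the following statement.
\begin{itemize}
\item[($\ast$)] If a solution is $L$-small on the $r$-ball about the initial point for $|t|\leqslant T'$, then it is $\theta L$-small on the $r$-ball about the endpoint for $|t|\leqslant T'-l-Ch$.
\end{itemize}
By Lemma \ref{curve}, any two points at distance at least $h^2$ from $\partial M$ are joined by such a curve whose length exceeds their distance by at most $Ch$. It therefore suffices to show that
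\begin{equation}\label{start}
u\text{ is }\theta\Lambda\text{-small on }B(x_0,ch)\times\{|t|\leqslant T-Ch\}.
\end{equation}
If $x_0\notin\partial M$, this follows from \eqref{lower}.

Let $x_0\in\partial M$. We work in a chart at $x_0$, with the extended metric. Choose $\varrho=ch$ so that the flat part of the half-ball $B_{4\varrho}^+$ lies in $O_h(x_0)$. Let $w$ be the convolution of $u$ with $G_\Lambda$, smoothly cut off to $|t|\leqslant h$. Fix $k$ and $|t|<T-h$. The function $w_k=\partial_t^kw(\cdot,t)$ is $\lesssim1$ in $L^\infty\cap H^1(B_{3\varrho}^+)$. On the flat part, $|w_k|\leqslant A$ for some $A\lesssim e^{-\Lambda}$.

Let $\bar w_k=\max\{-A,\min\{w_k,A\}\}$. Testing $\Delta_gw_k=w_{k+2}$ against $\bar w_k$ times a cut-off gives $\|\bar w_k\|_{H^1(B_{2\varrho}^+)}^2\lesssim A$. The functions $w_k$ and $\bar w_k$ have the same trace on the flat part, so this trace is $\lesssim e^{-\Lambda/2}$ in $H^{1/2}$. A linear extension operator then provides a function $z$ that has the same trace as $w$ on the flat part and satisfies $\|\partial_t^kz\|_{H^1(B_{2\varrho}^+)}\lesssim e^{-\Lambda/2}$.

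Extend $w-z$ by zero to $B_{2\varrho}$. By the Neumann condition, the extension solves the wave equation with the source
$$\zeta\longmapsto-\int_{B_{2\varrho}^+}\big(\zeta\,\partial_t^2z+\langle\nabla z,\nabla\zeta\rangle_g\big)\,dV_g.$$
This source and its time derivatives are $\lesssim e^{-\Lambda/2}$ in $H^{-1}(B_{2\varrho})$. Cut it off in time, solve the corresponding Dirichlet problem in $B_{2\varrho}$ with zero data in the past, and subtract the solution. By the energy estimate, we obtain a solution $v$ of the homogeneous equation in $B_{2\varrho}\times\{|t|<T-2h\}$ with
$$\big\|\partial_t^k\big(v-w1_{\{x_n\geqslant0\}}\big)\big\|_{L^2(B_{2\varrho})}\lesssim e^{-\Lambda/2}.$$
By Section \ref{standard} and interpolation on each half-ball, $|v-w1_{\{x_n\geqslant0\}}|\leqslant e^{-c\Lambda}$ on $B_\varrho$.

In particular, $|v|\leqslant2$ on $B_\varrho$, and $|v|\leqslant e^{-c\Lambda}$ on its lower half. Extend $v$ by zero in time. By \eqref{lower} and ($\ast$), applied along segments in $B_\varrho$, the function $v/2$ is $\theta\Lambda$-small on $B_{\varrho/2}\times\{|t|\leqslant T-Ch\}$. Hence $|G_\mu*G_\Lambda*u|\leqslant Ce^{-\kappa\mu}$ on $B_{\varrho/2}^+\times\{|t|\leqslant T-Ch\}$ for $\mu=\theta\Lambda$. Now \eqref{lower} gives \eqref{start}. \qed

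\section{Comparison of the two manifolds}\label{sec-comp}

\subsection{The mixed wave kernel}
Let $M_1,M_2$ be as in Theorem \ref{main}, with distance functions $d_1,d_2$. For $i=1,2$, $x\in M_1$ and $y\in M_2$, define
$$\mathcal K_\mu^i(t,x,y)=\sum_{j=1}^\infty e^{-\lambda_j^i/2\mu}\cos\Big(t\sqrt{\lambda_j^i}\Big)\varphi_j^1(x)\varphi_j^2(y).$$
The kernel $\mathcal K^1_\mu$ solves the wave equation in $(t,x)$, and $\mathcal K^2_\mu$ solves it in $(t,y)$. By \eqref{weyl}, both have H\"older norm at most $C\mu^C$ for $\mu\geqslant1$. The closeness of the eigenvalues and \eqref{weyl} also give
\begin{equation}\label{K12}
|\mathcal K_\mu^1-\mathcal K_\mu^2|\leqslant\delta^{1/2}\qquad\text{for }|t|\leqslant D,\quad1\leqslant\mu\leqslant|\log\delta|,
\end{equation}
when $\delta$ is small.

Let $h$ be small, and let $\theta=\exp(-h^{-C})$ be the factor in Theorem \ref{uc}. Put $\mu_k=\theta^{3k}|\log\delta|$. We shall use only the levels $k\leqslant k_0$, where $k_0$ depends only on the class $\mathcal M$, and we assume that
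\begin{equation}\label{hdelta}
\mu_{k_0}\geqslant\theta^{-2}.
\end{equation}
Then fixed powers of $\mu_k$ and $1/\theta$ are negligible in comparison with $e^{\theta\mu_k}$. Define the \emph{arrival time}
$$T_k(x,y)=\sup\big\{T\in[0,D]:\ |\mathcal K^1_{\mu_k}(t,x,y)|\leqslant e^{-\theta\mu_k}\text{ for }|t|<T\big\}.$$

\begin{lemma}\label{arrival}
The following statements hold, and so do those obtained by exchanging the two manifolds.
\begin{enumerate}[(1)]
\item $T_{k+1}\geqslant T_k-h$.
\item If $T_k(\cdot,y)\geqslant T$ on $O_h(x_0)$, then $T_{k+1}(x,y)\geqslant T-d_1(x,x_0)-Ch$, provided that $d_1(x,\partial M_1)\geqslant h^2$ or $d_1(x,x_0)\leqslant h^2$.
\item If $T\leqslant D$ and $T_k(x,\cdot)>0$ on $B(y,T)$, then $T_{k+1}(x,y)\geqslant T-h$.
\item For every $x\in M_1$ there is $y\in M_2$ with $T_k(x,y)=0$.
\item $T_0(z,y)\geqslant d_2(\Phi(z),y)-h$ for all $z\in\Gamma_1$ and $y\in M_2$.
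\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{K12} we may use either kernel. We have $\mathcal K^i_{\mu_{k+1}}=G_\mu*\mathcal K^i_{\mu_k}$ for some $\mu\in[\mu_{k+1},2\mu_{k+1}]$. So (1) follows from \eqref{lower}. For (2), apply Theorem \ref{uc} to the kernel divided by $C\mu_k^C$, with $\Lambda=\theta\mu_k$.

For (3), write $\mathcal K^2_{\mu_k}(0,x,\cdot)=f_1+f_2$, where $f_1$ is the restriction to $B(y,T)$. Then $\|f_1\|_{L^2}\leqslant Ce^{-\theta\mu_k}$. The wave $\cos(t\sqrt{-\Delta})f_2$ vanishes on $B(y,h/2)$ for $|t|\leqslant T-h/2$. Hence for $|t|\leqslant T-h$,
$$\|\mathcal K^2_{\mu_{k+1}}(t,x,\cdot)\|_{L^2(B(y,h/2))}\leqslant Ce^{-\theta\mu_k}+C\mu_k^Ce^{-h^2\mu/8},$$
and we conclude by interpolation.

Statement (4) holds because $\|\mathcal K^1_{\mu_k}(0,x,\cdot)\|_{L^2}\geqslant|\varphi_1^1(x)|\geqslant c$.

For (5), the closeness of the data shows that $\mathcal K^1_{\mu_0}(t,z,y)$ is within $2\delta^{1/2}$ of the kernel of $G_{\mu_0}*\cos(t\sqrt{-\Delta})$ on $M_2$, evaluated at $(\Phi(z),y)$. By finite speed of propagation and interpolation in each variable, the latter is at most $C\mu_0^Ce^{-ch^2\mu_0}$ for $|t|\leqslant d_2(\Phi(z),y)-h$.
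\end{proof}

\subsection{Proof of Theorem \ref{main}}
We call a pair $(x,y)$ \emph{matched at level $k$} if
\begin{align*}
T_k(x',y')&\geqslant d_2(y,y')-O(h)&&\text{for all }x'\in O_h(x),\ y'\in M_2,\\
T_k(x',y')&\geqslant d_1(x,x')-O(h)&&\text{for all }x'\in M_1,\ y'\in O_h(y).
\end{align*}
The constants in $O(h)$ may grow with $k$, which is harmless since $k\leqslant k_0$. By Lemma \ref{arrival}(1), a matched pair remains matched at the later levels. By Lemma \ref{arrival}(5), the pair $(z,\Phi(z))$ is matched at level $0$ for every $z\in\partial M_1$ or, in the closed case, for every $z$ in a ball of fixed radius about $o_1$.

Let $Z_k=\{T_k=0\}$, and call the distance to the boundary the \emph{depth}. Suppose that $(x,y)\in Z_{k+1}$ and that one of the two points, say $x$, has depth at least $\sqrt h/2$. Then $y$ has depth at least $h^2$. Otherwise $d_2(y,\Phi(z))<h^2$ for some $z\in\partial M_1$, and Lemma \ref{arrival}(2) in the second variable gives $T_{k+1}(x,y)\geqslant d_1(x,z)-O(h)>0$. We may therefore use Lemma \ref{arrival}(2) in both variables, which yields
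\begin{equation}\label{dist}
d_1(x,x_0)=d_2(y,y_0)+O(h)\quad\text{for every pair }(x_0,y_0)\text{ matched at level }k.
\end{equation}
Let $\rho_i$ be the distance to $\partial M_i$, or to $o_i$ in the closed case. By \eqref{dist},
\begin{equation}\label{rho}
\rho_1(x)=\rho_2(y)+O(h).
\end{equation}

Fix a small constant $r$ with $20r\leqslant r_*$, where $r_*$ is given by Lemma \ref{separate}. Let $\Omega_i(j)$ be the set of points of $M_i$ that have depth at least $\sqrt h$ and satisfy $\rho_i\leqslant jr$. We claim that for $j\geqslant10$, every point of $\Omega_1(j)\cup\Omega_2(j)$ belongs to a pair matched at level $2j$.

In the closed case, we already know this for $j=10$. In all other cases we argue by induction, with $k=2j-2$. By symmetry it suffices to consider $x\in\Omega_1(j)$, and for $j>10$ we may assume that $x\notin\Omega_1(j-1)$. By Lemma \ref{arrival}(4), there is $y$ with $(x,y)\in Z_{k+1}$. If $j=10$, let $A_i=\partial M_i$. If $j>10$, take shortest paths realizing $\rho_1(x)$ and $\rho_2(y)$. On each of them take the point where $\rho_i=(j-3)r$, and let $A_i$ be the ball of radius $r$ about that point.

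In both cases, every point of $A_1\cup A_2$ belongs to a pair matched at level $k$. By \eqref{rho}, Lemma \ref{separate} applies to $(x,A_1)$ and to $(y,A_2)$. Let $(x',y')\in Z_{k+1}$ with $d_1(x,x')<h$. By \eqref{dist}, we have $d_2(y,a)=d_2(y',a)+O(h)$ for every $a\in A_2$. Hence $d_2(y,y')=O(h)$. In the same way, $(x',y')\in Z_{k+1}$ and $d_2(y,y')<h$ imply $d_1(x,x')=O(h)$. Lemma \ref{arrival}(3) now shows that $(x,y)$ is matched at level $k+2$. This proves the claim.

Take $j=10+\lceil D/r\rceil$ and $k_0=2j+1$. Let $Z$ be the set of pairs in $Z_{k_0}$ in which at least one point has depth at least $2\sqrt h$. By Lemma \ref{arrival}(4), both projections of $Z$ are $C\sqrt h$-dense. Let $(x,y),(x',y')\in Z$. By \eqref{rho} and the claim, $x'$ is matched with some point $y''$ at level $k_0-1$. Applying \eqref{dist} twice, we get $d_2(y',y'')=O(h)$ and
$$d_1(x,x')=d_2(y,y'')+O(h)=d_2(y,y')+O(h).$$
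Therefore $d_{GH}(M_1,M_2)\leqslant C\sqrt h$. Condition \eqref{hdelta} holds for $h=C(\log|\log\delta|)^{-c}$, and \eqref{loglog} follows. If the data coincide, we let $\delta\to0$. \qed

\subsection{Proof of Theorem \ref{curv}}
We use two known results on coordinates. On a closed $v$-noncollapsed manifold with $\|R_M\|_{L^q}\leqslant K_1$, $q>n/2$, every point has a harmonic chart of uniform size in which the metric is uniformly elliptic and uniformly bounded in $W^{2,q}$; see \cite{A,Pe}. On a $v$-noncollapsed three-manifold with boundary satisfying the bound in (2), the same holds with $q=2$ and with boundary harmonic charts; see \cite[Theorem 1.1]{Cz}.

If $n\geqslant4$ and $q>n-2$, then $(s,p)=(2,q)$ satisfies \eqref{range}. If $n\leqslant3$ and $q>n/2$, then $W^{2,q}$ embeds locally in $H^s$ for some $s>n/2$. After rescaling the charts and cutting off, the manifolds in (1) and (2) thus lie in a fixed class $\mathcal M$. An isometry of the boundaries is uniformly bi-Lipschitz for the ambient distances. So (1) and (2) follow from Theorem \ref{main}.

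For (3), let $M$ be a closed $n$-manifold with simple spectrum \cite{U}. Let $N_1,N_2$ be the isospectral flat three-manifolds of \cite{DR}, multiplied by a flat torus if $n>3$. They have equal volumes and different first Betti numbers. Rescale them by a common factor so that they share no nonzero eigenvalue with $M$. Fix an observation ball $\Gamma\subset M$ and a point away from its closure. Make $M$ flat on the $2\varrho$-ball about this point, keeping the curvature bounded. Then form the connected sum $X_{i,\varrho}$ of $M$ and $N_i$, using a fixed neck rescaled by $\varrho$.

The $L^{n/2}$-norm of the curvature is scale invariant, so these manifolds satisfy the bounds in (3) uniformly in $\varrho$. As $\varrho\to0$, they converge to the one-point unions $M\vee N_i$, which are not homeomorphic to each other. The two halves of $X_{i,\varrho}$ are uniformly bi-Lipschitz to $M$ and $N_i$ with a small ball removed. Hence a uniform Sobolev inequality holds, and functions bounded in $H^1$ do not concentrate in $L^2$ on the neck. Since a point has zero capacity, the min-max principle shows that the eigenvalues and eigenspaces converge to those of the disjoint union $M\sqcup N_i$.

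The limiting eigenvalues do not depend on $i$. On $\Gamma$, and up to sign, the first two eigenfunctions converge to constants determined by the volumes. Every other eigenfunction converges on $\Gamma$ to the corresponding eigenfunction of $M$ if its limiting eigenvalue belongs to $M$, and to zero otherwise. The convergence is uniform, by elliptic regularity. Thus the data of $X_{1,\varrho}$ and $X_{2,\varrho}$ are $\delta$-close with $\delta\to0$, while their Gromov--Hausdorff distance stays bounded away from zero. \qed

\section{Technical lemmas}\label{tech}

\begin{lemma}\label{rescale}
Let $\chi\in C_c^\infty(\R^n)$. For $f\in H^{s,p}(\R^n)$ and $0<r\leqslant1$,
$$\big\|\chi\,\big(f(r\,\cdot)-f(0)\big)\big\|_{H^{s,p}}\leqslant C_\chi r^\alpha\|f\|_{H^{s,p}}.$$
\end{lemma}

\begin{proof}
Split $f=f_1+f_2$ smoothly into frequencies below and above $1/r$. Since $f\in C^\alpha$ with $\alpha<1$, the function $f_1(r\,\cdot)-f_1(0)$ and all its derivatives are $O(r^\alpha)$ on the support of $\chi$. The function $f_2(r\,\cdot)$ has no low frequencies. Its $H^{s,p}$-norm is therefore comparable to the homogeneous norm, which scales by $r^{s-n/p}=r^\alpha$. Finally, $f_2(0)=O(r^\alpha)$.
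\end{proof}

\begin{lemma}\label{curve}
Let $h\leqslant c$, and let $x,y\in M$ be at distance at least $h^2$ from $\partial M$. Then $x$ and $y$ are joined by a curve of length at most $d(x,y)+Ch$ that stays at distance at least $h^C$ from $\partial M$.
\end{lemma}

\begin{proof}
Put $l=h^{1/\alpha}$, and divide a shortest path into at most $D/l+1$ arcs of length at most $l$. Move each division point other than $x,y$ by at most $hl$, to a point at distance at least $chl$ from the boundary. Join consecutive points by straight segments in a chart. By \eqref{eucl}, each arc gains length at most $Chl$. In the chart, the distance to the boundary is comparable to an affine function, so the segments stay at distance at least $c\min\{h^2,hl\}$ from it.
\end{proof}

\begin{lemma}\label{separate}
There are $r_*,C>0$ with the following property. Let $r\leqslant r_*$ and $y\in M$. Suppose that either $A=B(z,r)$ with $d(y,z)\leqslant4r$, or $A=\partial M$ with $d(y,\partial M)=r>0$. Then
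$$d(y,y')\leqslant C\sup_{a\in A}|d(y,a)-d(y',a)|\qquad\text{for all }y'\in M.$$
\end{lemma}

\begin{proof}
Denote the supremum by $\eps$. Since $d(y,y')\leqslant8r+\eps$, we may assume that $\eps/r$ is small. Use coordinates normalized at $y$. By \eqref{eucl}, the affine function $a\mapsto|y'-a|^2-|y-a|^2$ is $O(r\eps+r^{2+\alpha})$ on $A\cap B(y,5r)$. This set contains a ball, or a boundary disc, of radius $cr$. In the second case we also have $|d(y',\partial M)-r|\leqslant\eps$. In both cases it follows that $|y-y'|\leqslant C(\eps+r^{1+\alpha})$, which is much smaller than $r$.

Assume $y\neq y'$, and let $e$ be the direction of $y'-y$. The directions from $y$ to the points $a\in A$ with $cr\leqslant|a-y|\leqslant Cr$ fill a spherical cap of fixed size. So one of these directions $\nu$, pointing to some $a$, satisfies $|\nu\cdot e|\geqslant2c_0$ with $c_0>0$ fixed. After exchanging $y$ and $y'$ if necessary, and normalizing again, we may assume that $\nu\cdot e\geqslant c_0$.

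Let $\xi$ be a unit speed shortest path from $y$ to $a$. By \eqref{eucl}, the triangle with vertices $y,\xi(t),\xi(2t)$ has Euclidean side lengths $t,t,2t$, up to errors $O(t^{1+\alpha})$. Hence its angle at $y$ is $O(t^{\alpha/2})$. Summing over dyadic scales, we see that every chord $\xi(t)-y$ makes an angle $O(r^{\alpha/2})$ with $\nu$.

Take $b=\xi(10|y-y'|/c_0)$. Euclidean geometry and \eqref{eucl} give
$$d(y',b)\leqslant d(y,b)-\tfrac12c_0|y-y'|.$$
Since $b$ lies on a shortest path from $y$ to $a$, it follows that $d(y',a)\leqslant d(y,a)-\frac12c_0|y-y'|$. Thus $|y-y'|\leqslant2\eps/c_0$.
\end{proof}

\end{document}
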